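\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\lk}{lk}

\title{Homological connectivity of random hypergraphs\\ in the presence of noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a homologically connected $d$-complex with full $(d-1)$-skeleton, a coboundary is determined by its values on the faces. We ask when it can be computed from noisy values on a random $(d+1)$-uniform hypergraph. Exhaustive search recovers almost all of it once the effective density $s$ satisfies $ns\to\infty$. For every $d\ge2$ we find a second, sharp threshold at $s=(\gamma_dn)^{-1/d}$, where $\gamma_2=256/27$ and $\gamma_d=(d+1)^{d+1}/d^d$ for $d\ge3$. Above it there is a polynomial-time algorithm, and below it all polynomials of degree $n^{\Omega(1)}$ fail. At the same point the homological filling area jumps from logarithmic to polynomial, and the sum-of-squares degree needed to prove that a cycle bounds jumps from constant to polynomial. The lower bounds for $d\ge3$ rest on a stability version of the lower bound theorem for arbitrary minimal cycles.
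\end{abstract}

\section{Introduction}

The connectivity theorem of Erd\H{o}s and R\'enyi~\cite{ER} can be read as a statement about information. Give each vertex of $G(n,p)$ a hidden sign, and reveal the product of the two signs on each edge. These products determine all other products precisely when the graph is connected. If each revealed product is wrong with a fixed probability less than $1/2$, the threshold still has order $\frac{\log n}{n}$, and this order is attained in polynomial time~\cite{ABBS}.

Homological connectivity has the same meaning in higher dimensions. Linial and Meshulam~\cite{LM} found its threshold for random $2$-complexes, and Meshulam and Wallach~\cite{MW} did so in every dimension. Cooley, Haxell, Kang and Spr\"ussel~\cite{CHKS} proved a hitting time theorem for the complex generated by a random $3$-uniform hypergraph, which was extended to higher uniformity in~\cite{CDKS}. In codimension one all these thresholds have order $\frac{\log n}{n}$. Above them, Gaussian elimination recovers a coboundary from its values on the faces, provided that these values contain no errors.

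Here we study what happens when there are errors. Unlike in the graph case, a polynomial gap opens between the density at which the data determine the answer and the density at which low-degree algorithms find it. We locate the latter exactly, in every dimension. It turns out to be governed by the higher-dimensional analogue of distance in $G(n,p)$, namely the size of a smallest chain with a given boundary.

\subsection{Definitions and model}

Fix $d\ge2$. Subsets of $[n]$ of size $d$, $d+1$ and $d+2$ are called \emph{ridges}, \emph{faces} and \emph{cells} respectively. We work over $\FF_2$, so a \emph{$k$-chain} is a family of $(k+1)$-sets and addition is symmetric difference. The boundary map $\partial$ sends a set to the sum of its subsets with one element fewer. A \emph{cycle} is a chain with boundary zero, and a \emph{circuit} is a minimal non-empty cycle. We write $V(z)$ for the vertex set of a chain $z$.

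Let $H=H^{d+1}(n,p)$ contain each face independently with probability $p$, and fix the face $\sigma=[d+1]$.

\begin{definition}
A \emph{filling} of $\sigma$ in $H$ is a chain $F\subset H$ with $\partial F=\partial\sigma$. The least size of a filling is denoted by $\Fill_H(\sigma)$, which is $\infty$ if there is none.
\end{definition}

The Linial--Meshulam complex with face set $H$ is homologically connected if and only if every $(d+1)$-set has a filling. Fillings depend only on $H$, so it makes no difference below whether we add the full $(d-1)$-skeleton as in~\cite{LM} or take the downward-closure as in~\cite{CHKS}.

In the noisy problem, each ridge $\tau$ has a hidden sign $\Phi_\tau$, chosen uniformly and independently. Each face $\rho$ then has the sign $X_\rho=\prod_{\tau\subset\rho}\Phi_\tau$. Given $0<\theta\le1$, we observe $Y_\rho=0$ for $\rho\notin H$ and, independently for each $\rho\in H$,
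\[
Y_\rho=\begin{cases}\phantom{-}X_\rho&\text{with probability }(1+\theta)/2,\\ -X_\rho&\text{with probability }(1-\theta)/2.\end{cases}
\]
The task is to find $X_\sigma$. By symmetry, a method which succeeds with probability $1-o(1)$ finds the signs of almost all faces. Both $p$ and $\theta$ may depend on $n$, and we call $s=p\theta^2$ the \emph{effective density}.

\begin{definition}
Write $Y^S=\prod_{\rho\in S}Y_\rho$. Let $\Corr_D$ be the supremum of $\EE(PX_\sigma)/\EE(P^2)^{1/2}$ over all non-zero
\[
P=\sum_{S\subset H,\ |S|\le D}c_S(H)\,Y^S,
\]
where the coefficients are arbitrary real functions of $H$.
\end{definition}

This class contains every polynomial of degree at most $D$ in the observations. Bounds for such polynomials are a standard form of evidence for the hardness of estimation problems~\cite{SchW,SoW}.

\subsection{Main results}

Throughout, $0<\eps<1$ is constant, $\omega$ is an arbitrary function tending to infinity, and \emph{whp} means with probability $1-o(1)$ as $n\to\infty$. Set
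\[
\gamma=\gamma_d=\begin{cases}256/27&\text{if }d=2,\\ (d+1)^{d+1}/d^d&\text{if }d\ge3,\end{cases}
\qquad
D(p)=\begin{cases}c\,p^{-2}&\text{if }d=2,\\ n^{\delta}&\text{if }d\ge3,\end{cases}
\]
where $c=c(\eps)$ and $\delta=\delta(d)$ are sufficiently small positive constants.

\begin{thm}\label{thm:recovery}
Suppose that $ns\to\infty$.
\begin{enumerate}
\item[(a)] Whp $X_\sigma$ can be found in time $\exp(\omega s^{-d})+n^{O(1)}$.
\item[(b)] If $\gamma ns^d\ge1+\eps$, then a randomised polynomial-time algorithm finds $X_\sigma$ whp, and $\Corr_{D}\to1$ for some $D=O(\log n)$.
\item[(c)] If $\gamma ns^d\le1-\eps$, then $\Corr_{D(s)}\to0$.
\end{enumerate}
\end{thm}

For $d=2$, the degree required is thus at most logarithmic above the threshold and at least linear below it. In the whole subcritical range, the bound $cs^{-2}$ matches the exponent of the running time in~(a), up to the factor $\omega$. Behind Theorem~\ref{thm:recovery} lies the following topological transition.

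\begin{thm}\label{thm:filling}
Suppose that $np\to\infty$. Then whp
\begin{enumerate}
\item[(a)] $\Fill_H(\sigma)\le\omega p^{-d}$;
\item[(b)] $\Fill_H(\sigma)=O(\log n)$ if $\gamma np^d\ge1+\eps$;
\item[(c)] $\Fill_H(\sigma)>D(p)$ if $\gamma np^d\le1-\eps$.
\end{enumerate}
\end{thm}

The same threshold decides how hard it is to \emph{prove} that $\partial\sigma$ bounds. Take a variable $t_\tau$ for each ridge, and write $t^z=\prod_{\tau\in z}t_\tau$. The system
\begin{equation}\label{eq:system}
t_\tau^2=1\ \text{ for all }\tau,\qquad t^{\partial\rho}=1\ \text{ for all }\rho\in H,\qquad t^{\partial\sigma}=-1
\end{equation}
is unsatisfiable exactly when $\sigma$ has a filling. A \emph{sum-of-squares refutation} of equations $q_i=0$ is an identity $-1=\sum h_iq_i+\sum g_k^2$ of real polynomials. Its degree is the largest degree of a summand.

\begin{thm}\label{thm:sos}
Suppose that $np\to\infty$. Whp the least degree of a sum-of-squares refutation of~\eqref{eq:system} is $O(1)$ if $\gamma np^d\ge1+\eps$, and is $\Omega(D(p)/\log n)$ if $\gamma np^d\le1-\eps$.
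\end{thm}

The constants $\gamma_d$ have appeared before for special kinds of fillings. Babson, Hoffman and Kahle~\cite{BHK} placed simple connectivity at $p=n^{-1/2+o(1)}$, and Luria and Peled~\cite{LuriaPeled} showed that $(\gamma_2n)^{-1/2}$ is the threshold for fillings by discs. Lubetzky and Peled~\cite{LubPeled} found the threshold for fillings by stacked triangulations, which is $(\gamma_dn)^{-1/d}$ for $d\ge3$. Theorem~\ref{thm:filling}(b) is a quantitative form of the existence halves of these results. Part~(c) says that no other chain of size at most $D(p)$ does better, whatever its topology. For $d=2$, general fillings were studied by counting surfaces in the work of Dotterrer, Guth and Kahle~\cite{DGK}, where the scale $p^{-2}$ appears up to a factor $n^{o(1)}$, and in a weighted model by Benjamini, Lubetzky and Peled~\cite{BLP}.

\subsection{Paper overview and proof methods}

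Section~\ref{sec:prelim} explains the constants and collects some tools. In Section~\ref{sec:cycles} we count circuits. For $d\ge3$ it is not enough to know that stacked spheres have the fewest faces, as in the lower bound theorem of Barnette~\cite{Barnette} and Kalai~\cite{Kalai}. We need to know that circuits with slightly more faces are rare. We prove that a circuit with $u+d+1$ vertices and $j$ faces more than the minimum bounds a chain of $u+O(j)$ cells (Lemma~\ref{lem:stability}). The proof contracts an edge and splits the result into circuits, a device due to Fogelsanger~\cite{Fog} and developed by Cruickshank, Jackson and Tanigawa~\cite{CJT}. For $d=2$ we cut surfaces into small planar pieces instead.

Section~\ref{sec:sub} treats the subcritical case. The link between noise and topology is Lemma~\ref{lem:percolation}, which bounds $\Corr_D^2$ by the probability of a small filling in $H^{d+1}(n,s)$. It is a low-degree counterpart of the information--percolation inequalities of~\cite{AB,PW}.

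Section~\ref{sec:super} treats the supercritical case. The estimator is a vote among fillings made of long chains of bounded pieces. These have almost the full growth rate $\gamma$, yet the vote can be evaluated by colour-coding~\cite{AYZ}. This follows the use of self-avoiding walks by Hopkins and Steurer~\cite{HS}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Intuition: Why these constants?}

Each filling $F$ of $\sigma$ provides a guess $Y^F$ for $X_\sigma$, with correlation $\theta^{|F|}$. If the guesses were independent, they would determine $X_\sigma$ once the sum of their squared correlations was large. The expectation of this sum is the expected number of fillings in $H^{d+1}(n,s)$.

A minimal filling with $u$ vertices outside $\sigma$ has at least $du+1$ faces. We will see that about $(\gamma n)^u$ fillings attain this bound, so together they contribute about $s(\gamma ns^d)^u$. If $\gamma ns^d>1$, this is large for $u$ of order $\log n$. Otherwise it is small, and the difficulty is to show that less economical fillings do not help.

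\subsection{Basic facts and notation}

The letter $C$ and implicit constants may depend on $d$ and $\eps$, and $C$ may change from line to line. For a chain $z$ and a vertex $x$, define the \emph{cone} and the \emph{link}
\[
x*z=\{\tau\cup\{x\}:x\notin\tau\in z\},\qquad \lk_xz=\{\tau\setminus\{x\}:x\in\tau\in z\}.
\]
If $z$ is a cycle, then so is $\lk_xz$, and $\partial(x*z)=z$. In particular, a non-zero cycle has a member avoiding any given vertex. A non-zero $k$-cycle has at least $k+2$ members, with equality only for the boundary of a simplex.

A \emph{stacked sphere} is obtained from the boundary of a cell by repeatedly replacing a face $\rho$ by $x*\partial\rho$ for a new vertex $x$. A \emph{tight sphere} means a stacked sphere if $d\ge3$, and any triangulated $2$-sphere if $d=2$. A tight sphere with $u+d+1$ vertices has $du+2$ faces, and connected sums of tight spheres are tight.

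The number of $(d+1)$-ary trees with $u$ nodes is $\frac1{du+1}\binom{(d+1)u}{u}$. For $d\ge3$ this is at most $\gamma^u$, and it counts the stacked spheres rooted at $\sigma$ with $u$ further unlabelled vertices. For $d=2$ the corresponding number of tight spheres is $\frac{2(4u+1)!}{(u+1)!\,(3u+2)!}\le\gamma^u$, by Tutte~\cite{Tutte}. In both cases, Stirling's formula shows that there are at least
\begin{equation}\label{eq:spheres}
k!\,\gamma^kk^{-O(1)}
\end{equation}
tight spheres on a given set of $k$ vertices, for $k$ large.

\begin{lem}\label{lem:sparse}
A non-empty proper subset $A$ of the faces of a tight sphere satisfies $|A|\le d(|V(A)|-d-1)+1$.
\end{lem}

\begin{proof}
For $d=2$ this follows from Euler's formula. It is clear for the boundary of a cell. For a larger stacked sphere, let $x*\partial\rho$ be the last subdivision. If $A$ contains all of $x*\partial\rho$, replace these faces by $\rho$. If it contains only some, delete them. Either step removes the vertex $x$ and lowers $|A|$ by at most $d$, so induction applies unless nothing is left. In that case $A$ is a proper subset of the boundary of a cell. If $A$ avoids $x$, induction applies directly.
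\end{proof}

A \emph{map} is a multigraph cellularly embedded in a closed connected surface. The \emph{Euler genus} of the surface is $2-\chi$, and we set $0^0=1$.

\begin{lem}\label{lem:maps}
\begin{enumerate}
\item[(i)] There are at most $C^Eg^g$ rooted maps with $E$ edges and Euler genus at most $g$.
\item[(ii)] From a cubic map with $f$ vertices and Euler genus $g$, one can delete $O(f/\sqrt K+\sqrt{gf})$ edges so that every component has at most $K$ vertices.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), take a spanning tree and a disjoint spanning tree of the dual. The number $h$ of remaining edges is the Euler genus, so $h\le\min\{g,E\}$. Record the first tree as a plane tree with all other half-edges attached, marking those of the $h$ remaining edges. There are $C^E$ possibilities, and at most $(4h)^h$ ways to pair and twist the marked half-edges. The result has one face, in which the other edges are non-crossing chords. These have at most $4^E$ arrangements.

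For (ii) on an orientable surface, deleting $O(\sqrt{gf})$ edges makes the graph planar~\cite{DV}, and deleting $O(f/\sqrt K)$ more leaves components of size at most $K$~\cite{LT}. Otherwise apply this to the orientable double cover, and delete every edge with a deleted lift.
\end{proof}

\section{Minimal cycles}\label{sec:cycles}

For a vertex set $V$ write $\nu(V)=|V|-d-1$. For a $d$-circuit $Z$ set
\[
u(Z)=\nu(V(Z)),\qquad j(Z)=|Z|-2-d\,u(Z).
\]
We call $j(Z)$ the \emph{excess} of $Z$. Our goal in this section is the following bound.

\begin{prop}\label{prop:firstmoment}
Suppose that $\gamma np^d\le1-\eps$ and $n$ is large. There is a constant $\eta>0$ such that for all $f\le D(p)+1$,
\[
\sum_Zp^{f-1}\le C\Big(p+\frac1{np}\Big)(1-\eta)^f,
\]
where the sum is over all circuits $Z$ on $[n]$ with $\sigma\in Z$ and $|Z|=f$.
\end{prop}

\subsection{A lower bound theorem}

We first show that the excess is non-negative. The induction requires a more general statement, in which we also allow $d=1$.

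\begin{definition}
A \emph{$d$-system} is a non-empty family $\cS=(z_i)_{i\in M}$ of non-zero $(d-1)$-cycles which sums to zero, while no non-empty proper subfamily does. With $V_i=V(z_i)$, its excess is
\[
e(\cS)=|M|-2-d\,\nu\Big(\bigcup_iV_i\Big)+d\sum_i\nu(V_i).
\]
\end{definition}

A circuit $Z$ gives the system $(\partial\rho)_{\rho\in Z}$, whose excess is $j(Z)$. Enlarging the sets $V_i$ cannot decrease the expression defining $e(\cS)$, so the next lemma also holds with supersets in their place.

\begin{lem}\label{lem:lbt}
Every $d$-system has non-negative excess.
\end{lem}

\begin{proof}
For $d=1$, each $V_i$ has at least two vertices and each vertex lies in at least two of the $V_i$. Hence $e(\cS)=\sum|V_i|-|\bigcup V_i|-|M|\ge0$. For $d\ge2$ we use induction on $d$, and then on $\sum|V_i|$.

\emph{Contracting an edge.} Fix a vertex $x\in\bigcup V_i$. The links $\lk_xz_i$ sum to zero, so there is a set $I\subset M$ for which $(\lk_xz_i)_{i\in I}$ is a $(d-1)$-system. Let $T=\bigcup_{i\in I}V_i$ and choose any $y\in T\setminus\{x\}$.

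For $i\in I$, let $z_i'$ be the image of $z_i$ under the chain map induced by $x\mapsto y$, and let $V_i'=(V_i\setminus\{x\})\cup\{y\}$. For $i\notin I$, keep $z_i'=z_i$ and $V_i'=V_i$. Since $\sum_{i\in I}z_i$ avoids $x$, the $z_i'$ still sum to zero. Let $I_0=\{i\in I:z_i'=0\}$, and note that $y\in V_i$ for all $i\in I_0$.

Partition the non-zero $z_i'$ into systems $\cS_1,\dots,\cS_r$. Let $J_k$ be the set of indices of $\cS_k$ which lie in $I$. It is non-empty by the minimality of $\cS$. Let $e_k$ be the excess of $\cS_k$ computed with the sets $V_i'$. Some $V_i$ with $i\in I$ contains $y$, and this set has been shrunk or discarded, so $e_k\ge0$ by induction.

Let $u=\nu(\bigcup V_i)$, and let $u_k$ be the corresponding quantity for the sets $V_i'$ of $\cS_k$. Put $T_k=\bigcup_{i\in J_k}V_i$ and $T_k'=\bigcup_{i\in J_k}V_i'$. Each vertex outside $T$ occurs in some $\cS_k$, and $T_k'\subset T$, so
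\[
u\le\nu(T)+\sum_k\big(u_k-\nu(T_k')\big).
\]
Passing from $V_i$ to $V_i'$ (for $i\in I$), or from $T_k$ to $T_k'$, lowers the size by one if the set contains $y$ and preserves it otherwise. Hence $\nu(T_k)-\nu(T_k')\le\sum_{i\in J_k}(\nu(V_i)-\nu(V_i'))$. Substituting into the definition of the excess gives
\begin{equation}\label{eq:drop}
e(\cS)-\sum_ke_k\ge|I_0|+2r-2-dW,
\end{equation}
where
\[
W=\nu(T)-\sum_{i\in I_0}\nu(V_i)-\sum_k\nu(T_k).
\]

\emph{Bounding $W$.} Divide $I$ into \emph{groups}, namely the singletons of $I_0$ and the sets $J_k$. If there is only one group, then it is $J_1$ because $|I|\ge2$. In this case $W=0$, and the right-hand side of~\eqref{eq:drop} is zero.

Otherwise, summing the links within each group gives a $(d-1)$-system. Apply the induction hypothesis to it, with the sets $V_i\setminus\{x\}$ and $T_k\setminus\{x\}$. This yields $|I_0|+r-2\ge(d-1)W$, and therefore
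\begin{equation}\label{eq:drop2}
e(\cS)-\sum_ke_k\ge r-W.
\end{equation}
The links of a non-empty proper collection of groups sum to a non-zero cycle. This cycle has a member avoiding $y$, which must also occur in another group. We can therefore order the groups so that each one after the first shares at least $d-1$ vertices other than $x,y$ with its predecessors. The number of vertices other than $x,y$ is $\nu(V_i)+d-1$ for $i\in I_0$, at most $\nu(T_k)+d$ for $J_k$, and $\nu(T)+d-1$ in total. Counting them group by group gives $W\le r$, and the lemma follows from~\eqref{eq:drop2}.
\end{proof}

\subsection{Stability in dimension at least three}

In this subsection all constants depend only on $d$.

\begin{lem}\label{lem:stability}
Let $d\ge3$ and $C_0=2d(d+1)+1$. Every $d$-circuit $Z$ is the boundary of a chain of at most $u(Z)+C_0\,j(Z)$ cells contained in $V(Z)$.
\end{lem}

\begin{proof}
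We use induction on $|Z|$, and write $u=u(Z)$ and $j=j(Z)$. The boundary of a cell has $u=1$ and $j=0$, so assume that $Z$ is not of this form.

\emph{Case 1: there are $P\subset Z$ and a face $\rho$ with $\partial P=\partial\rho$ and $2\le|P|\le|Z|-2$.} By minimality $\rho\notin Z$, and both $P+\rho$ and $(Z\setminus P)+\rho$ are circuits smaller than $Z$. Their parameters satisfy $u\le u_1+u_2$ and $j=j_1+j_2+d(u_1+u_2-u)$. The sum of the two chains given by induction is therefore small enough.

\emph{Case 2: every vertex lies in at least $C_0$ faces.} Then $|Z|\ge2d|V(Z)|$, so $j\ge|Z|/2$. A cone over $Z$ from one of its vertices has at most $2j$ cells.

\emph{Case 3: neither of the above holds.} Carry out the construction in the proof of Lemma~\ref{lem:lbt} at a vertex $x$ lying in fewer than $C_0$ faces. The set $I$ is $x*L$ for a $(d-1)$-circuit $L\subset\lk_xZ$. If $L$ were the boundary of a face, then either $P=x*L$ would put us in Case~1, or $Z$ would be the boundary of a cell. So it is not.

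We claim that some vertex $y$ lies in at least $d+1$ members of $L$. Otherwise every vertex link in $L$ is the boundary of a $d$-set. Say $\lk_yL=\partial\tau$, and take $y'\in\tau$. We know $d-1\ge2$ members of $\lk_{y'}L$, and their union is $(\tau\cup\{y\})\setminus\{y'\}$. So $\lk_{y'}L$ is the boundary of this set, and $\tau\in L$. Thus $L=\partial(\tau\cup\{y\})$, a contradiction.

Use such a vertex $y$ in the construction, so that $|I_0|\ge d+1$. Each $\cS_k$ comes either from a smaller circuit, or from two copies of one face, in which case $u_k=e_k=0$. We regard $J_1,\dots,J_r$ as a partition of the members of $L$ which avoid $y$. These members cover $V(L)\setminus\{y\}$, so
\[
W=\Big|\bigcup_kV(J_k)\Big|+1-d-\sum_k\big(|V(J_k)|-d\big).
\]
We show that $\Delta=j-\sum_ke_k$ is positive. If $r=1$, then $W=1$ and~\eqref{eq:drop} gives $\Delta\ge1$.

Let $r\ge2$. The chains $\partial J_k$ sum to $\lk_yL$. Suppose that the boundary of a non-empty proper union $J$ of the classes $J_k$ is disjoint from the boundaries of all the other classes. Then $\partial J\subset\lk_yL$, so $J+y*\partial J$ is a non-empty proper subcycle of $L$, which is impossible. We may thus order the classes so that each $\partial J_k$ with $k\ge2$ has a member in common with an earlier one. Let $\kappa$ be such a member of $\partial J_r$. It has $d-1$ vertices.

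Suppose that $J_r$ shares no further vertex with the earlier classes. Then $\partial J_r\setminus\{\kappa\}\subset\lk_yL$. Let $P\subset Z$ consist of the faces which index $\cS_r$, together with $x*y*(\partial J_r\setminus\{\kappa\})$. The faces which index $\cS_r$ have boundary $\partial(x*J_r+y*J_r)$, and $x*J_r+y*J_r+x*y*\partial J_r$ is a cycle. Hence $\partial P=\partial(\kappa\cup\{x,y\})$. Moreover, $P$ contains the indices of $\cS_r$ and avoids those of $\cS_1$, so $2\le|P|\le|Z|-2$. This is Case~1, which we have excluded.

Consequently $J_r$ shares at least $d$ vertices with the earlier classes, and each of $J_2,\dots,J_{r-1}$ shares at least $d-1$. This gives $W\le r-1$, and so $\Delta\ge1$ by~\eqref{eq:drop2}.

Finally, $Z$ is the sum of the circuits $\cS_k$ and the boundary of $x*y*L$, a chain of at most $C_0-1$ cells. The systems $\cS_k$ have fewer than $|Z|$ members in total, so $d\sum u_k\le du+\Delta$. By induction, the number of cells needed is at most
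\[
C_0-1+\sum_k(u_k+C_0e_k)\le u+C_0j-(C_0-1)(\Delta-1)\le u+C_0j.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:count}
Let $d\ge3$. The number of circuits $Z\ni\sigma$ on $[n]$ with $u(Z)=u$ and $j(Z)=j$ is at most $(\gamma n)^uf^{C_1j}$, where $f=du+j+2$ and $C_1=C_1(d)$.
\end{cor}

\begin{proof}
Take the chain of cells given by Lemma~\ref{lem:stability}. At each face, pair up the cells which contain it, leaving one unpaired exactly when the face lies in $Z$. The pairs define a graph on the cells. The boundary of each component is a subcycle of $Z$, so one component has boundary $Z$.

Take a spanning tree of this component, rooted at the unpaired cell at $\sigma$. Each cell is entered through one face, and each of its other $d+1$ faces leads to at most one child. So $Z$ is determined by a $(d+1)$-ary tree with $m\le u+C_0j$ nodes, together with the vertex which each cell adds to its entry face. In breadth-first order, exactly $u$ cells add a vertex not seen before. Each of the others has at most $u+d+1\le f$ choices. The number of circuits is therefore at most
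\[
\sum_{m=u}^{u+C_0j}\gamma^m\binom mu n^uf^{m-u}\le(\gamma n)^uf^{C_1j}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:firstmoment} for $d\ge3$]
Take $\delta=1/(2dC_1)$, so that $f^{C_1}p\le1/2$. By Lemma~\ref{lem:lbt} and Corollary~\ref{cor:count}, the sum is at most
\[
p\sum_{\substack{u,j\ge0\\ du+j+2=f}}(\gamma np^d)^u(f^{C_1}p)^j\le pf\max\big\{(1-\eps)^{1/d},\tfrac12\big\}^{f-2}.\qedhere
\]
\end{proof}

\subsection{Dimension two}

Let $Z\ni\sigma$ be a $2$-circuit with $f$ faces. At each edge, pair up the faces containing it and glue each pair along that edge. This produces a closed surface $\Sigma$ made of $f$ triangles, together with a map onto $Z$. The surface is connected since $Z$ is minimal. If it has Euler genus $g$, then it has $f/2+2-g$ vertices, so $g\le f/2$.

The graph of $\Sigma$ has no loops, but it may have parallel edges. Let $U$ be the space of $1$-cycles spanned by the sums of two parallel edges. Every element of $U$ maps to zero in $Z$. If a non-zero element of $U$ bounded a set of triangles in $\Sigma$, this set would be a non-empty proper subcycle of $Z$. Hence $\dim U\le\dim H_1(\Sigma;\FF_2)=g$, and so at most $2g$ edges have a parallel partner.

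Let $N(f,g)$ be the number of rooted loopless triangulations with $f$ triangles, Euler genus $g$ and at most $2g$ edges having a parallel partner.

\begin{lem}\label{lem:surfaces}
$N(f,g)\le C\big((1+\eps)\gamma\big)^{f/2}(Cg)^g$.
\end{lem}

\begin{proof}
We will choose a large constant $K$ and then a small constant $\alpha>0$. If $g\ge\alpha f$ or $f\le K$, the claim follows from Lemma~\ref{lem:maps}(i). Assume that neither holds.

Cut $\Sigma$ along the edges given by Lemma~\ref{lem:maps}(ii) for the dual map, and along all edges with a parallel partner. The pieces are surfaces with boundary, each with at most $K$ triangles. Their interiors are disjoint, so at most $g$ of them are non-planar. Cut these into single triangles. The total number of cut edges is $E=O(f/\sqrt K+\sqrt{gf}+Kg)$.

Consider a piece with $t$ triangles and $b\ge1$ boundary edges. Two parallel edges in it must both lie on its boundary, and then they form a boundary component of length two. Glue each such component shut, and cone off every other boundary component. We obtain a simple plane triangulation with at most $t+b$ triangles. The piece can be recovered from it by marking at most $b$ vertices and edges. By Tutte's formula, there are at most $\gamma^{t/2}K^{O(b)}$ rooted pieces with these parameters.

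The pieces and cut edges form a connected multigraph with $E$ edges, which is a minor of the dual map. By Lemma~\ref{lem:maps}(i) there are at most $C^Eg^g$ choices for it. The sizes of the pieces, and the way each cut edge is attached, can be specified in $K^{O(E)}$ ways. There are at most $6f$ roots. Thus
\[
N(f,g)\le6f\,\gamma^{f/2}K^{O(E)}g^g,
\]
with an absolute implicit constant. For $K$ large and then $\alpha$ small, we have $K^{O(E)}\le(1+\eps)^{f/4}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:firstmoment} for $d=2$]
The circuit is determined by $\Sigma$, rooted at $\sigma$, and by the images of its other $f/2-1-g$ vertices. Put $\lambda=(1+\eps)\gamma np^2\le1-\eps^2$. The sum is at most
\[
\sum_{g\le f/2}N(f,g)\,n^{f/2-1-g}p^{f-1}\le\frac C{np}\sum_{g\le f/2}\lambda^{f/2-g}\Big(\frac{C\lambda g}n\Big)^g.
\]
Since $g\le cp^{-2}$, we have $C\lambda g/n\le1/2$ if $c$ is small enough. Each summand is then at most $\max\{\lambda,1/2\}^{f/2}$.
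\end{proof}

\section{The subcritical case}\label{sec:sub}

We start with the two upper bounds which hold on both sides of the threshold. Each uses only the first $m$ vertices.

\begin{proof}[Proof of Theorems~\ref{thm:recovery}(a) and~\ref{thm:filling}(a)]
For recovery, take $m=\min\{n,\lceil\omega^{1/(2d)}/s\rceil\}$, so that $ms\to\infty$. Among the at most $2^{\binom md}$ sign vectors $X'$ on the faces of $[m]$ which come from signs on ridges, choose one maximising $\sum_\rho Y_\rho X'_\rho$, breaking ties uniformly. This takes the stated time. If $X'$ differs from $X$ on $h$ faces, then by the exponential Markov inequality it scores at least as well as $X$ with probability at most
\[
\big(1-p+p\sqrt{1-\theta^2}\big)^h\le e^{-sh/2}.
\]
By a union bound, whp the maximiser is wrong on $o(m^{d+1})$ faces. By symmetry, it is correct at $\sigma$ whp.

For fillings, define $m$ in the same way with $p$ in place of $s$. Let $\pi$ be the probability that $\partial\sigma$ is not spanned by the boundaries of the other faces of $H$ inside $[m]$. The faces of $H$ inside $[m]$ with this property have independent boundaries, so $p\pi\binom m{d+1}\le\binom md$ and $\pi=o(1)$. A smallest filling inside $[m]$ also has independent boundaries, and hence has at most $\binom md$ faces.
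\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filling}(c)]
A smallest filling is either $\{\sigma\}$, or $Z\setminus\{\sigma\}$ for a circuit $Z\ni\sigma$. Summing Proposition~\ref{prop:firstmoment} over $f$ gives
\[
\Pr\big(\Fill_H(\sigma)\le D(p)\big)=O\Big(p+\frac1{np}\Big)=o(1).\qedhere
\]
\end{proof}

The next lemma shows that noise is at least as harmful to low-degree polynomials as deleting faces.

\begin{lem}\label{lem:percolation}
Let $H'=H^{d+1}(n,s)$. For every $D$ we have $\Corr_D^2\le\Pr(\Fill_{H'}(\sigma)\le D)$.
\end{lem}

\begin{proof}
Averaging over the hidden signs and the noise, for $S,S'\subset H$ we have
\[
\EE(Y^SY^{S'}\mid H)=\theta^{|S+S'|}\,\mathbf 1_{\partial S=\partial S'},\qquad
\EE(Y^SX_\sigma\mid H)=\theta^{|S|}\,\mathbf 1_{\partial S=\partial\sigma}.
\]
Deleting from $P$ all terms with $\partial S\ne\partial\sigma$ therefore preserves $\EE(PX_\sigma)$ and does not increase $\EE(P^2)$. So assume that there are no such terms.

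Generate $H'$ by keeping each face of $H$ independently with probability $\theta^2$, and put
\[
Q=\sum_Sc_S(H)\,\theta^{-|S|}\,\mathbf 1_{S\subset H'}.
\]
Then $\EE(Q)=\EE(PX_\sigma)$. Since $2|S\cup S'|-|S|-|S'|=|S+S'|$, we also have $\EE(Q^2)=\EE(P^2)$. Moreover, $Q=0$ unless $\Fill_{H'}(\sigma)\le D$. The lemma follows from $\EE(Q)^2\le\Pr(Q\ne0)\,\EE(Q^2)$.
\end{proof}

Theorem~\ref{thm:recovery}(c) follows from Lemma~\ref{lem:percolation} and Theorem~\ref{thm:filling}(c) at density $s$. For Theorem~\ref{thm:sos} we need an isoperimetric inequality.

\begin{lem}\label{lem:iso}
Suppose that $np\to\infty$ and $\gamma np^d\le1-\eps$. There is a constant $C_2$ such that whp every $F\subset H$ which contains no circuit and has $|F|+|\partial F|\le D(p)$ satisfies $|F|\le C_2|\partial F|\log n$.
\end{lem}

\begin{proof}
Let $1\le b\le f\le D(p)$. A given circuit with $f$ faces has at most $b$ faces outside $H$ with probability at most $f^bp^{f-b}$. By Proposition~\ref{prop:firstmoment}, the expected number of such circuits on $[n]$ is at most $n^{O(b)}(1-\eta)^f$. Summing over $b$ and $f$, whp they all satisfy $f\le Cb\log n$.

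Now let $F'$ be a cone over $\partial F$, so that $|F'|\le|\partial F|$. The cycle $F+F'$ is a disjoint union of circuits with at most $D(p)$ faces each. Each of them contains some number $b\ge1$ of faces of $F'$, and its other faces lie in $H$. Hence $|F|\le|F'|+C|F'|\log n$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:sos}]
A \emph{derivation of width $w$} from equations of the form $t^z=\pm1$ is a sequence of such equations, each with $|z|\le w$. Each is either a given equation or the product of two earlier ones, reduced using $t_\tau^2=1$. Grigoriev~\cite{Grig} and Schoenebeck~\cite{Schoen} showed that, for equations with boundedly many variables each, if no derivation of width $w$ reaches $1=-1$, then every sum-of-squares refutation has degree $\Omega(w)$.

Assume the conclusions of Lemma~\ref{lem:iso} and Theorem~\ref{thm:filling}(c). Let $w$ be maximal with $3C_2(w+d+1)\log n\le D(p)$. We claim that every equation in a derivation of width $w$ from~\eqref{eq:system} has the form
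\[
t^{\partial F+a\partial\sigma}=(-1)^a,\qquad\text{where }a\in\FF_2,\ F\subset H\text{ and }|F|\le D(p)/3.
\]
This holds for the given equations. For a product, add the two chains and then remove circuits for as long as possible. The resulting chain $F$ has at most $2D(p)/3$ faces and $|\partial F|\le w+d+1$, so Lemma~\ref{lem:iso} restores the bound. The equation $1=-1$ would thus give a filling with at most $D(p)/3$ faces, and there is none.
\end{proof}

\section{The supercritical case}\label{sec:super}

Define $s_0$ by $\gamma ns_0^d=1+\eps$. Fix $\beta>0$ with $(1-2\beta)(1+\eps)>1$, and partition $[n]\setminus\sigma$ into $V_0$ and $V_1$ with $|V_0|=\lfloor\beta n\rfloor$. Let $k$ be a large constant and put $k'=k+d+1$.

\begin{definition}
Let $\tau,\tau'$ be disjoint faces avoiding $V_1$. A \emph{tube} between them is a set $T$ of faces such that
\begin{itemize}
\item $T\cup\{\tau,\tau'\}$ is a tight sphere, and every face of $T$ meets $V_1$;
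\item there are $k$ vertices outside $\tau\cup\tau'$, they lie in $V_1$, and they induce a connected subgraph of the $1$-skeleton of $T$.
\end{itemize}
\end{definition}

A tube has $dk'$ faces and boundary $\partial\tau+\partial\tau'$. Let $N$ be $\binom{|V_0|}{d+1}$ times the number of tubes between two given faces.

To bound $N$ from below, note that any two disjoint faces lie in a stacked sphere with no other vertices: list their vertices one face after the other, and take the boundary of the sum of all cells formed by consecutive vertices. Start with a tight sphere on $k$ vertices of $V_1$. At two of its faces, take connected sums with such stacked spheres containing $\tau$ and $\tau'$ respectively. Removing $\tau$ and $\tau'$ leaves a tube, and each tube arises from at most $k^{O(1)}$ spheres. By~\eqref{eq:spheres}, for large $n$,
\begin{equation}\label{eq:gain}
Ns_0^{dk'}\ge k^{-O(1)}\big((1-2\beta)(1+\eps)\big)^k\ge3,
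\end{equation}
where we fix $k$ large enough for the last inequality.

Let $\ell=\lceil\log_2n\rceil$. A \emph{branch} from a face $\tau_0$ consists of faces $\tau_1,\dots,\tau_\ell\subset V_0$ and tubes $T_i$ between $\tau_{i-1}$ and $\tau_i$. Its chain is $T_1+\dots+T_\ell+\tau_\ell$, which has boundary $\partial\tau_0$. We say that $T_i$ \emph{introduces} the $k'$ vertices of $V(T_i)\setminus\tau_{i-1}$.

A \emph{configuration} consists of an \emph{apex} $z\in V_0$ and a branch from each of the $d+1$ faces of $z*\partial\sigma$, such that $z$ and all the introduced vertices are distinct. Let $\cB$ be the set of configurations. We use the same letter for a configuration $B$ and for the union of the chains of its branches. Then $\partial B=\partial\sigma$, and all configurations have the same number $O(\log n)$ of faces.

\begin{lem}\label{lem:overlap}
Fix $B\in\cB$ and choose $B'\in\cB$ uniformly at random. For all $s_0\le s\le1$ we have $\EE(s^{-|B\cap B'|})=1+o(1)$, uniformly in $B$.
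\end{lem}

\begin{proof}
By monotonicity we may take $s=s_0$. It suffices to prove that
\begin{equation}\label{eq:overlap}
\sum_{\emptyset\ne A\subset B}\Pr(A\subset B')\,s^{-|A|}=o(1).
\end{equation}
Fix $A$. Call a tube of $B$ \emph{full}, \emph{empty} or \emph{partial} according as all, none or only some of its faces lie in $A$. A \emph{run} is a maximal sequence of consecutive full tubes. A branch is \emph{complete} if its whole chain lies in $A$.

\emph{The deficiency of $A$.} Consider one branch. Let $A_i=A\cap T_i$, and let $u_i=|V(A_i)\cap V_1|$ and $b_i=|\tau_i\cap(V(A)\cup\sigma)|$. Put $a_i=1$ if $b_i=d+1$, and $a_i=0$ otherwise. For $1\le i\le\ell$ define
\[
j_i=d(u_i+b_i)-|A_i|.
\]
A full tube has $j_i=0$ and $a_{i-1}=a_i=1$. An empty tube has $j_i=db_i\ge2a_i$. For a partial tube, apply Lemma~\ref{lem:sparse} to $A_i$ together with those of $\tau_{i-1},\tau_i$ which lie inside $V(A)\cup\sigma$. This gives
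\[
|A_i|+a_{i-1}+a_i\le d(u_i+b_{i-1}+b_i-d-1)+1.
\]
As $d\ge2$, it follows that
\begin{equation}\label{eq:partial}
j_i\ge a_i+1-a_{i-1}.
\end{equation}
In all cases $j_i\ge0$, and $j_i\ge2$ whenever $a_{i-1}=0$ and $a_i=1$.

The \emph{deficiency} of the branch is $\sum_ij_i-\mathbf 1_{\tau_\ell\in A}$. It equals $-1$ for a complete branch. For any other branch it is non-negative: if $\tau_\ell\in A$, then the last tube which is not full has $a_i=1$, and hence $j_i\ge1$.

Let $J$ be the sum of the deficiencies of the incomplete branches, plus $d$ if $z\in V(A)$. We claim that $J\ge1$. We may assume that $z\notin V(A)$, so that $a_0=0$ in every branch. Consider a branch meeting $A$. If some $a_i$ equals $1$, then the first such $i$ has $j_i\ge2$. If not, then $\tau_\ell\notin A$ and some tube is partial, and this tube has $j_i\ge1$ by~\eqref{eq:partial}. This proves the claim.

\emph{Counting the sets $A$.} Each branch has $\sum_ij_i\le J+1$. A partial tube with $j_i=0$ has $a_{i-1}=1$ and $a_i=0$, so between two of them lies a tube with $j_i\ge2$. A run which does not start its branch is preceded by a tube with $j_i\ge1$. Hence there are $O(J)$ partial tubes and $O(J)$ runs. In particular, at most $(\log n)^{O(J)}$ sets $A$ have a given value of $J$.

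Let $m$ be the number of full tubes and $r$ the number of complete branches, so that $m\ge r\ell$. Let $u'$ be the number of vertices of $V(A)\setminus\sigma$ which are not introduced by full tubes. The bounds above give $u'=O(J)$, and the definition of $J$ gives
\begin{equation}\label{eq:size}
|A|=d(u'+k'm)-J+r.
\end{equation}

\emph{The probability that $A\subset B'$.} A tube of $B$ contained in $B'$ must be a tube of $B'$. Indeed, its vertices in $V_1$ are connected, so they lie in a single tube of $B'$. That tube then contains all its faces, and the two have equal size. The ends of a tube are determined by its boundary, so each run of $A$ appears as consecutive tubes of $B'$.

Choose the position and direction of every run in $B'$, in $(\log n)^{O(J)}$ ways. Expose first the starting faces of the runs, then the runs tube by tube, and finally test whether the remaining vertices of $A$ belong to $B'$. Only $O(\log n)$ vertices are ever exposed. So each of the $u'$ vertices not introduced by a full tube is matched with conditional probability $O(\log n/n)$, and each full tube with conditional probability at most $(1+o(1))/N$. By~\eqref{eq:gain} and~\eqref{eq:size},
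\[
\Pr(A\subset B')\,s^{-|A|}\le(\log n)^{O(J)}(ns^d)^{-u'}\,2^{-m}s^{J-r}\le(\log n)^{O(J)}s^J.
\]
Here we used that $ns^d$ is constant and that $2^{-m}\le n^{-r}\le s^r$. The sum in~\eqref{eq:overlap} is therefore at most $\sum_{J\ge1}(s(\log n)^C)^J=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recovery}(b)]
Let $P=\sum_{B\in\cB}Y^B$, and let $b$ be the number of faces of a configuration. Since $\partial B=\partial\sigma$, for all $B,B'\in\cB$ we have
\[
\EE(Y^BX_\sigma)=(p\theta)^b,\qquad\EE(Y^BY^{B'})=(p\theta)^{2b}s^{-|B\cap B'|}.
\]
Lemma~\ref{lem:overlap} gives $\EE(P^2)=(1+o(1))\,\EE(PX_\sigma)^2$, so $\Corr_b\to1$.

For the algorithm, let $h=1+(d+1)\ell k'$ be the number of vertices of a configuration outside $\sigma$. Colour $[n]\setminus\sigma$ uniformly at random with $h$ colours. A given configuration is \emph{colourful}, meaning that these $h$ vertices receive distinct colours, with probability $q=h!/h^h\ge e^{-h}=n^{-O(1)}$. Take $R=\lceil n/q\rceil$ independent colourings, and let $w_B$ be the number of them in which $B$ is colourful, divided by $Rq$. Then $\EE(w_B)=1$ and $\EE(w_Bw_{B'})\le1+1/n$. Thus
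\[
\widetilde P=\sum_{B\in\cB}w_BY^B
\]
also satisfies $\EE(\widetilde P^2)=(1+o(1))\,\EE(\widetilde PX_\sigma)^2$. By Chebyshev's inequality, whp its sign is $X_\sigma$.

It remains to sum $Y^B$ over the colourful configurations of one colouring. For a face $\tau$, an integer $0\le i\le\ell$ and a set $\Gamma$ of $ik'$ colours, let $G_i(\tau,\Gamma)$ be the sum of the monomials of all branches from $\tau$ with $i$ tubes whose introduced vertices use each colour of $\Gamma$ once. Then $G_0(\tau,\emptyset)=Y_\tau$ and
\[
G_i(\tau,\Gamma)=\sum_{(T,\tau')}Y^T\,G_{i-1}(\tau',\Gamma\setminus\Gamma_T).
\]
The sum is over tubes $T$ from $\tau$ to a face $\tau'\subset V_0$ whose introduced vertices have distinct colours forming a set $\Gamma_T\subset\Gamma$. There are $n^{O(1)}$ values to compute, each a sum of $O(n^{k'})$ terms. Finally, sum the product of the $d+1$ relevant values of $G_\ell$ over all choices of the apex and all divisions of the other colours among the branches. There are at most $n(d+1)^h=n^{O(1)}$ such choices.
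\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filling}(b) and the upper bound in Theorem~\ref{thm:sos}]
Take $\theta=1$ above. Whp $P\ne0$, so $H$ contains a configuration $B$. This is a filling with $O(\log n)$ faces.

List its faces $\rho_1,\dots,\rho_b$ branch by branch and tube by tube, and put $F_i=\rho_1+\dots+\rho_i$. Then $|\partial F_i|=O(1)$ for all $i$. Modulo bounded-degree multiples of the polynomials $t_\tau^2-1$,
\[
\sum_{i=1}^bt^{\partial F_{i-1}}\big(t^{\partial\rho_i}-1\big)-\big(t^{\partial\sigma}+1\big)=-2.
\]
Dividing by $2$ gives a refutation of bounded degree.
\end{proof}

\section{Concluding remarks}

\subsection{Other algorithms}

Our lower bounds concern low-degree polynomials and sum-of-squares proofs. They do not exclude all efficient algorithms. Indeed, for $\theta=1$ Gaussian elimination succeeds whenever $np\to\infty$, by Theorem~\ref{thm:filling}(a). We conjecture that for every fixed $\theta<1$, no polynomial-time algorithm finds $X_\sigma$ with probability bounded above $1/2$ when $\gamma ns^d\le1-\eps$.

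\subsection{Higher dimension}

For $d=2$, Theorem~\ref{thm:filling} shows that the subcritical filling area has order $p^{-2}$. For $d\ge3$ we have the exact threshold, but a gap remains between the bounds $n^\delta$ and $\omega p^{-d}$ below it. We expect $p^{-d}$ to be the truth. This would follow if the bound in Corollary~\ref{cor:count} could be replaced by $C((1+\eps)\gamma n)^u(Cf)^{j/d}$.

\subsection{The critical window}

The running time of our algorithm is a power of $n$ whose exponent grows as $\eps\to0$. It would be interesting to determine the width of the transition, and to decide whether the same threshold can be reached with an exponent independent of $\eps$.

\end{document}
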